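\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\st}{\operatorname{star}}
\newcommand{\lk}{\operatorname{link}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\setlist[enumerate]{label={\normalfont(\roman*)}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\title[The embedding problem for hyperbolic groups]{Bottlenecks in quasi-median graphs and the embedding problem for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

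\begin{abstract}
We prove that no algorithm decides whether one hyperbolic group embeds in another, even if both are right-angled Coxeter groups of dimension at most $11$. By contrast, the isomorphism problem is solvable for hyperbolic groups, and the embedding problem is solvable for two-dimensional right-angled Coxeter groups.

The proof uses hyperplanes in the quasi-median graph of a graph product as bottlenecks, following Valiunas, to force every embedding to extend one prescribed homomorphism. Injectivity of that homomorphism is shown to be undecidable by encoding a Collatz-type function in a Coxeter group that virtually fibres in two ways. We also find a single torsion-free hyperbolic group $H$ such that it is undecidable which torsion-free hyperbolic groups contain $H$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All three of Dehn's decision problems are solvable for hyperbolic groups. The hardest of them, the isomorphism problem, was settled through work of Sela \cite{sela95}, Dahmani and Groves \cite{dgr}, and Dahmani and Guirardel \cite{dgu}. Our subject is the problem that results when surjectivity is dropped.

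\begin{defn}
The \emph{embedding problem} for a class of groups asks for an algorithm which, given finite presentations of groups $H$ and $G$ in the class, decides whether there is an injective homomorphism $H \to G$.
\end{defn}

For hyperbolic groups there is some evidence on each side. A hyperbolic group has only finitely many conjugacy classes of subgroups isomorphic to a given one-ended finitely presented group \cite{delzant}. On the other hand, the Rips construction \cite{rips} shows that many questions about finitely generated subgroups are undecidable \cite{bms}. That construction does not settle the embedding problem, since it relies on subgroups that are not finitely presented.

More is known for right-angled groups. The \emph{right-angled Coxeter group} $W(\Gamma)$ of a finite graph $\Gamma$ is generated by the vertices of $\Gamma$, subject to the relations that vertices are involutions and adjacent vertices commute. The \emph{dimension} of $\Gamma$, or of $W(\Gamma)$, is the size of a largest clique. By Moussong's theorem \cite[Corollary 12.6.3]{davis}, $W(\Gamma)$ is hyperbolic exactly when $\Gamma$ is \emph{square-free}, meaning that it has no induced $4$-cycle. Building on work of Dani and Levcovitz on subgroups of finite index \cite{dl}, Genevois solved the embedding problem for right-angled Coxeter groups of dimension two \cite{gen19}. For right-angled Artin groups of dimension two it was solved by Casals-Ruiz \cite{cr}, using the extension graph of Kim and Koberda \cite{kk}.

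To our knowledge, the problem has remained open both for hyperbolic groups and for general right-angled Coxeter groups. We show that it is unsolvable in the intersection of these two classes.

\begin{thmx} \label{t:main}
No algorithm decides, given square-free graphs $\Delta$ and $\Gamma$ of dimension at most $11$, whether $W(\Delta)$ embeds in $W(\Gamma)$. In fact, the set of such pairs for which an embedding exists is not recursively enumerable. In particular, the embedding problem is unsolvable for hyperbolic groups, and for right-angled Coxeter groups.
\end{thmx}

The proof of Theorem \ref{t:main} is completed in Section \ref{s:racg}.

One difficulty is that we must control all embeddings at once. For this we use an idea of Valiunas \cite[Section 3.2]{val}, who showed that the contact graph of a quasi-median graph is a quasi-tree, extending a theorem of Hagen \cite{hagen}. His argument is that a hyperplane separating two carriers is a bottleneck: every chain of carriers from one to the other has to meet it. We apply this exactly rather than coarsely. If a configuration of hyperplanes is too well connected to pass through any bottleneck, then all its carriers share a vertex. This lets us prescribe the images of chosen generators.

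For a finite set $D$, let $W(D)$ be the free product of groups of order two indexed by $D$. A \emph{clique homomorphism} $\psi\colon W(D) \to W(Y)$ is one that sends each $v \in D$ to the product of the vertices of a non-empty clique $C_v$ of $Y$.

\begin{thmx} \label{t:realise}
There is an algorithm which, given a square-free graph $Y$ of dimension at most $3$ and a clique homomorphism $\psi\colon W(D) \to W(Y)$, produces square-free graphs $\Delta$ and $\Gamma$ of dimension at most $11$ such that $W(\Delta)$ embeds in $W(\Gamma)$ if and only if $\psi$ is injective.
\end{thmx}

Theorem \ref{t:realise} is proved in Section \ref{s:rigid}.

The other difficulty is to make injectivity undecidable when the target is hyperbolic, so that subgroups of $F_2 \times F_2$ are unavailable. Call a tuple of group elements \emph{free} if it is a free basis of the subgroup it generates.

\begin{thmx} \label{t:free}
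There exist a bipartite square-free graph $Y$, an integer $k \geq 2$, and a computable sequence $T_1,T_2,\ldots$ of $k$-tuples of non-trivial elements of the commutator subgroup of $W(Y)$, such that $\{ n \mid T_n \text{ is free} \}$ is not recursively enumerable.
\end{thmx}

Theorem \ref{t:free} is proved in Section \ref{s:free}.

Torsion is essential in the proof of Theorem \ref{t:realise}. If we leave the class of Coxeter groups, however, we can do without torsion, and we can also fix the group to be embedded.

\begin{thmx} \label{t:tf}
There is a torsion-free hyperbolic group $H$ for which no algorithm decides, given a finite presentation of a torsion-free hyperbolic group $G$, whether $H$ embeds in $G$.
\end{thmx}

Theorem \ref{t:tf} is proved in Section \ref{s:tf}.

\begin{rmk}
The closest predecessors of Theorem \ref{t:free} that we know are recent. Kazachkov \cite{kaz} found a finitely generated free subgroup with undecidable membership problem in the right-angled Artin group of a pentagon. From it, Yang and Zhang \cite{yz} deduced that free generation by integral matrices is undecidable. Carvalho \cite{carvalho} proved that the Post correspondence problem for free groups is undecidable. None of these results gives a hyperbolic ambient group, and we do not use them.

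Two further ideas have precedents. Maps that send generators to products over cliques were used to embed right-angled Artin groups in \cite{cdk}. The separation of an extension graph by stars, a counterpart of the bottleneck property, appears in \cite{kk}.
\end{rmk}

Section \ref{s:prelim} collects the background. Sections \ref{s:rigid} and \ref{s:free} are independent of each other. Section \ref{s:racg} links them by turning any tuple of elements into a clique homomorphism, and Section \ref{s:tf} deals with torsion-free groups.

\section{Preliminaries} \label{s:prelim}

Graphs that define groups are finite and simplicial, and we often identify an induced subgraph with its vertex set. A \emph{clique} is any set of pairwise adjacent vertices. We write $\lk(v)$ for the set of neighbours of $v$, and we put $\st(v) = \lk(v) \cup \{v\}$ and $\st(\sigma) = \bigcap_{v \in \sigma} \st(v)$.

\subsection{Graph products and quasi-median graphs}

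Suppose each vertex $v$ of a graph $\Gamma$ is given a \emph{rank} $\rho(v) \geq 1$. Let $G_v = (\Z/2)^{\rho(v)}$, and let $G_\Gamma$ be the graph product of these groups over $\Gamma$. Then $G_\Gamma = W(\Gamma^\rho)$, where $\Gamma^\rho$ is obtained by replacing each $v$ with a clique of $\rho(v)$ vertices. If $\Gamma$ is square-free then so is $\Gamma^\rho$, and the dimension of $\Gamma^\rho$ is the largest total rank of a clique of $\Gamma$.

For $A \subseteq \Gamma$, let $G_A$ be the subgroup generated by the $G_v$ with $v \in A$. It is a retract of $G_\Gamma$, it is finite exactly when $A$ is a clique, and $G_A \cap G_B = G_{A \cap B}$. The following is also standard; see \cite{green,barkauskas}.

\begin{lem} \label{l:finite}
Every finite subgroup of $G_\Gamma$ is conjugate into $G_\sigma$ for some clique $\sigma$. If $K \leq G_\sigma$ projects non-trivially to $G_v$ for each $v \in \sigma$, then the centraliser of $K$ is $G_{\st(\sigma)}$.
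\end{lem}

Let $X$ be the Cayley graph of $G_\Gamma$ in which $g$ and $gs$ are joined by an edge with \emph{label} $v$ whenever $s \in G_v \setminus \{1\}$. A \emph{hyperplane} is a class of edges for the equivalence relation generated by lying in a common triangle or being opposite in a square. The \emph{carrier} $\cN(J)$ of a hyperplane $J$ is the subgraph spanned by its edges. The \emph{sectors} of $J$ are the components that remain when these edges are deleted from $X$. We say $J$ \emph{separates} two sets if they lie in two different sectors. In the \emph{contact graph}, two hyperplanes are adjacent when their carriers meet.

\begin{thm}[Genevois {\cite[Chapter 2 and Section 8.1]{gen17}}] \label{t:qm}
The graph $X$ is quasi-median, and it has the following properties.
\begin{enumerate}
\item All edges of a hyperplane have the same label. The carriers of the hyperplanes with label $v$ are the cosets $gG_{\st(v)}$.
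\item If $P$ and $Q$ are disjoint carriers, then there is a geodesic from $P$ to $Q$ such that the hyperplane through each of its edges separates $P$ from $Q$.
\item Finitely many pairwise intersecting carriers have a common vertex.
\end{enumerate}
\end{thm}

We use the bottleneck property from \cite{val} in the following form.

\begin{lem} \label{l:bottle}
Let $P = gG_{\st(v)}$ be a carrier.
\begin{enumerate}
\item If $P$ meets two sectors of a hyperplane $J$ with label $z$, then $z \in \st(v)$ and $P$ meets $\cN(J)$.
\item Any carrier disjoint from $P$ is separated from $P$ by a hyperplane whose label is not in $\st(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the subgraph $P$ is connected, so it contains an edge of $J$; and all its edges have labels in $\st(v)$. For (ii), take the hyperplane through the first edge of the geodesic in Theorem \ref{t:qm}(ii). That edge leaves $P$, so its label is not in $\st(v)$.
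\end{proof}

\subsection{Partial actions}

The next notion is a version of a folded Stallings graph; compare the completions of \cite{dl}.

\begin{defn}
Let $Y$ be a graph. A \emph{$Y$-set} is a set $\cZ$ together with, for each $y \in Y$, an involution $\zeta \mapsto \zeta \cdot y$ of a subset of $\cZ$. We require that if $y$ and $y'$ are adjacent and both are defined at $\zeta$, then $\zeta \cdot y \cdot y'$ and $\zeta \cdot y' \cdot y$ are defined and equal.
\end{defn}

A word in the vertices of $Y$ can be \emph{read} from $\zeta$ if its letters can be applied one after another, starting at $\zeta$. Let $\Stab(\zeta) \leq W(Y)$ consist of the elements represented by words that can be read from $\zeta$ and end at $\zeta$. If no letter fixes a point, we form a $2$-complex $|\cZ|$ by joining $\zeta$ to $\zeta \cdot y$ with an edge labelled $y$, and filling in each closed path labelled $yy'yy'$ with $y$ and $y'$ adjacent.

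\begin{lem} \label{l:yset}
Let $\cZ$ be a $Y$-set and let $\zeta \in \cZ$.
\begin{enumerate}
\item If a word can be read from $\zeta$, then so can every reduced word representing the same element of $W(Y)$, and the two readings end at the same point.
\item If no letter fixes a point, then $\pi_1(|\cZ|,\zeta) \cong \Stab(\zeta)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Tits' solution of the word problem \cite[Theorem 3.4.2]{davis}, a word can be turned into any equivalent reduced word by deleting subwords $yy$ and swapping consecutive letters that are adjacent in $Y$. Both moves preserve readability and the endpoint; for a swap of $yy'$, apply the axiom at the point reached after $y$. This proves (i). For (ii), reading labels gives a surjection $\pi_1(|\cZ|,\zeta) \to \Stab(\zeta)$. It is injective because both moves are homotopies in $|\cZ|$.
\end{proof}

\subsection{Tree products}

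A \emph{tree product} is the fundamental group of a finite tree of groups. The normal form theorem gives the following; see \cite[Proposition 2.7]{bass}.

\begin{lem} \label{l:tree}
Let $\Psi$ be a homomorphism between two tree products over the same tree, which maps each vertex group injectively into the corresponding vertex group. Suppose that, inside each vertex group, the preimage of each incident edge group is the corresponding edge group. Then $\Psi$ is injective.
\end{lem}

\section{Rigidity in the contact graph} \label{s:rigid}

Our goal here is Theorem \ref{t:realise}. We construct the two groups in Section \ref{ss:frames}, show that a subgroup common to both is rigid in Section \ref{ss:bottle}, and conclude in Section \ref{ss:realise}. Fix $Y$, $D$, $\psi$ and the cliques $C_v$ as in the theorem. We may assume $D \neq \varnothing$.

\subsection{Frames} \label{ss:frames}

We introduce a set $\cA$ of new vertices, called \emph{anchors}, each with an associated clique $C(a)$ of $Y$. For every $v \in D$ there are anchors $a_v$, $a_v'$, and $a_{v,y}$ for $y \in C_v$, with
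\[
C(a_v) = C(a_v') = C_v, \qquad C(a_{v,y}) = C_v \setminus \{y\}.
\]
List the anchors as $\alpha_1,\ldots,\alpha_\ell$, and note that $\ell \geq 3$. The \emph{frame} $\Theta$ is the graph consisting of a cycle $c_0,c_1,\ldots,c_{2\ell}$ and the anchors, with $\alpha_j$ joined to $c_j$ and $c_{j+\ell}$. We define two graphs containing it.
\begin{itemize}
\item The graph $\Gamma$ is obtained from $\Theta \sqcup Y$ by joining each anchor $a$ to all vertices of $C(a)$.
\item The graph $\Delta$ is obtained from $\Theta \sqcup D$ by joining each $v \in D$ to $a_v$ and $a_v'$.
\end{itemize}
Give rank $1$ to the vertices of $Y$ and $D$, rank $4$ to the anchors, rank $6$ to $c_1$, and rank $5$ to all other $c_j$. The graphs required by Theorem \ref{t:realise} will be $\Delta^\rho$ and $\Gamma^\rho$. Stars and links below are taken in $\Gamma$.

\begin{lem} \label{l:frame}
The graphs $\Delta^\rho$ and $\Gamma^\rho$ are square-free and have dimension at most $11$. Moreover:
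\begin{enumerate}
\item if $i \in \Theta$ and $y \in \lk(i)$, then $\st(i) \cap \st(y)$ is a clique;
\item every $z \in \Theta$ has neighbours $j,j' \in \Theta$ with $\st(j) \cap \st(j') = \{z\}$;
\item for every $z \in \Gamma$, the graph $\Theta \setminus \st(z)$ is non-empty and connected, and it contains a neighbour of each vertex of $\Theta \cap \lk(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Distinct anchors are non-adjacent and have no common neighbour in $\Theta$, and the two neighbours of an anchor are at distance $\ell \geq 3$ along the cycle. Hence $\Theta$ has girth at least $5$.

A $4$-cycle of $\Gamma$ lying in neither $\Theta$ nor $Y$ contains an edge from an anchor $a$ to a vertex $y \in Y$. If the other neighbour of $a$ on the $4$-cycle is in $Y$, there is a chord, since $C(a)$ is a clique. Otherwise that neighbour is some $c_j$. The fourth vertex is then adjacent to both $c_j$ and $y$, so it is a second anchor adjacent to $c_j$, which is impossible. Thus $\Gamma$ is square-free, and the same argument applies to $\Delta$. A clique of either graph has total rank at most $6+5$ if it lies in $\Theta$, and at most $4+3$ otherwise.

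In (i), the intersection is $\{i,y\}$ if $y \in \Theta$, and lies in $\{i\} \cup C(i)$ if $y \in Y$. In (ii), any two neighbours of $z$ in $\Theta$ will do. Indeed, $\Theta$ has girth at least $5$, and the two are not both anchors, so they have no common neighbour in $Y$.

We turn to (iii). If $z \in Y$, only anchors are removed from $\Theta$, and the claim is clear. If $z = c_j$, what remains of the cycle is a path, and every remaining anchor is attached to that path. If $z = \alpha_j$, the cycle is cut into two arcs, and every other anchor is attached to both. Finally, if $z \in \Theta$ then each vertex of $\Theta \cap \lk(z)$ has a neighbour in $\Theta$ other than $z$, and this neighbour is outside $\st(z)$ because $\Theta$ has no triangles.
\end{proof}

\subsection{Bottlenecks} \label{ss:bottle}

Let $\Phi\colon G_\Theta \to G_\Gamma$ be an injective homomorphism. We first show that it carries $\Theta$ into the contact graph.

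\begin{lem} \label{l:carriers}
For each $i \in \Theta$, the set $\cN_i = \{ g \in G_\Gamma \mid g^{-1}\Phi(G_i)g = G_i \}$ is the carrier of a hyperplane with label $i$. If $i$ and $j$ are adjacent, then $\cN_i \cap \cN_j \neq \varnothing$.
\end{lem}

\begin{proof}
Suppose that a conjugate $K$ of $\Phi(G_i)$ lies in a clique subgroup; such a conjugate exists by Lemma \ref{l:finite}. Let $\sigma$ be the smallest clique with $K \leq G_\sigma$. Since $K$ has rank at least $4$ and $Y$ has dimension at most $3$, the clique $\sigma$ contains a vertex $\pi(i)$ of $\Theta$. The vertex $i$ has two non-adjacent neighbours in $\Theta$, so the centraliser $G_{\st(\sigma)}$ of $K$ is infinite. Thus $\st(\sigma)$ is not a clique, and Lemma \ref{l:frame}(i) gives $\sigma = \{\pi(i)\}$. In particular, $\rho(\pi(i)) \geq \rho(i)$. The vertex $\pi(i)$ does not depend on $K$, as it can be read off from the image of $\Phi(G_i)$ in the abelianisation.

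Let $\cN_i'$ be the set of $g$ with $g^{-1}\Phi(G_i)g \leq G_{\pi(i)}$. The group $G_{\pi(i)}$ is an abelian retract, so an element that conjugates $K$ into $G_{\pi(i)}$ must centralise $K$. By Lemma \ref{l:finite}, $\cN_i'$ is therefore a left coset of $G_{\st(\pi(i))}$.

Let $i,j \in \Theta$ be adjacent. Then $g^{-1}\Phi(G_i \times G_j)g \leq G_\tau$ for some $g$ and some clique $\tau$. By the first paragraph, $g \in \cN_i' \cap \cN_j'$ and $\pi(i),\pi(j) \in \tau$. Since $\rho(i)+\rho(j) \geq 9$ exceeds the rank of every vertex, $\pi(i) \neq \pi(j)$. Hence $\pi\colon \Theta \to \Theta$ maps edges to edges.

As $\pi$ does not decrease ranks, it maps the cycle to itself and fixes $c_1$. An endomorphism of an odd cycle is an automorphism, so $\pi$ restricts to the identity or to the reflection in $c_1$. The images of $c_j$ and $c_{j+\ell}$ are at distance $\ell \geq 3$ along the cycle, so their common neighbour $\pi(\alpha_j)$ is an anchor. The reflection sends $c_2$ to $c_0$, which is adjacent to no anchor. So $\pi$ is the identity on the cycle, and then also on the anchors. Comparing orders gives $\cN_i' = \cN_i$.
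\end{proof}

\begin{prop} \label{p:rigid}
There exists $g \in G_\Gamma$ such that $g^{-1}\Phi(G_i)g = G_i$ for all $i \in \Theta$.
\end{prop}

\begin{proof}
We must show that the carriers $\cN_i$ have a common vertex. By parts (ii) and (iii) of Theorem \ref{t:qm}, it suffices to show that no hyperplane separates two of them. So let $J$ be a hyperplane, with label $z$. We will find one sector of $J$ that meets every $\cN_i$.

If $i \notin \st(z)$, then $\cN_i$ lies in a single sector of $J$, by Lemma \ref{l:bottle}(i). Carriers of adjacent vertices meet, and $\Theta \setminus \st(z)$ is connected, so this is the same sector $\Sigma$ for all such $i$. If $i \in \lk(z)$, then $i$ has a neighbour in $\Theta \setminus \st(z)$, and so $\cN_i$ meets $\Sigma$.

It remains to treat $i = z$, in the case $z \in \Theta$. Suppose that $\cN_z$ misses $\Sigma$, and take $j,j'$ as in Lemma \ref{l:frame}(ii). Each of $\cN_j$ and $\cN_{j'}$ meets both $\cN_z$ and $\Sigma$, and hence meets $\cN(J)$ by Lemma \ref{l:bottle}(i). The carrier $\cN(J)$ meets $\Sigma$, so $\cN(J)$ and $\cN_z$ are distinct, and therefore disjoint, cosets of $G_{\st(z)}$. By Lemma \ref{l:bottle}(ii), they are separated by a hyperplane with label $z' \neq z$. Each of $\cN_j$ and $\cN_{j'}$ meets two of its sectors, so $z' \in \st(j) \cap \st(j') = \{z\}$. This is a contradiction.
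\end{proof}

\subsection{Prescribing a homomorphism} \label{ss:realise}

\begin{proof}[Proof of Theorem \ref{t:realise}]
The construction is effective, so by Lemma \ref{l:frame} we need only show that $G_\Delta$ embeds in $G_\Gamma$ if and only if $\psi$ is injective.

Let $\Phi\colon G_\Delta \to G_\Gamma$ be injective. By Proposition \ref{p:rigid}, after conjugating we have $\Phi(G_i) = G_i$ for all $i \in \Theta$. For $v \in D$, the element $\Phi(v)$ centralises $G_{a_v}$ and $G_{a_v'}$. Since $\st(a_v) \cap \st(a_v') = C_v$, it is the product of a subset of $C_v$. If this subset omitted a vertex $y$, then $\Phi(v)$ would centralise $G_{a_{v,y}} = \Phi(G_{a_{v,y}})$. That is impossible, as $v$ is not adjacent to $a_{v,y}$ in $\Delta$. Hence $\Phi(v) = \psi(v)$ for all $v \in D$, and $\psi$ is injective.

Conversely, suppose $\psi$ is injective. Let $\Psi\colon G_\Delta \to G_\Gamma$ be the homomorphism that equals $\psi$ on $W(D)$ and the identity on $G_\Theta$. Let $a$ be one of the anchors introduced for $v$, and put $L_a = \psi^{-1}(G_{C(a)})$. As $C(a) \subseteq C_v$ and $\psi$ is injective, $L_a$ centralises $v$, so $L_a \leq \langle v \rangle$. It follows that $L_a = \langle v \rangle$ if $a \in \{a_v,a_v'\}$, and $L_a = 1$ otherwise.

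Thus $G_{D \cup \cA}$ is a tree product with centre $W(D)$, leaves $L_a \times G_a$ and edge groups $L_a$. Likewise $G_{Y \cup \cA}$ is a tree product with centre $W(Y)$, leaves $G_{C(a)} \times G_a$ and edge groups $G_{C(a)}$. By Lemma \ref{l:tree}, $\Psi$ is injective on $G_{D \cup \cA}$. In particular, the preimage of $G_\cA$ in $G_{D \cup \cA}$ is $G_\cA$. Applying Lemma \ref{l:tree} to
\[
G_\Delta = G_{D \cup \cA} *_{G_\cA} G_\Theta \qquad \text{and} \qquad G_\Gamma = G_{Y \cup \cA} *_{G_\cA} G_\Theta
\]
shows that $\Psi$ is injective.
\end{proof}

\section{Free subgroups of a hyperbolic Coxeter group} \label{s:free}

We now prove Theorem \ref{t:free}. The undecidable problem comes from Section \ref{ss:conway}. In Section \ref{ss:fibre} we build two fibres whose cosets serve as counters, and in Section \ref{ss:counters} we connect these counters.

\subsection{Conway's function} \label{ss:conway}

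\begin{thm}[Conway \cite{conway}] \label{t:conway}
There is a finite list $q_1,\ldots,q_s$ of positive rational numbers for which no algorithm decides whether the following process stops, given a positive integer $n$ to start from: repeatedly multiply by the first $q_j$ that gives an integer, and stop if there is none.
\end{thm}

Define $\varphi\colon \Z \to \Z$ by $\varphi(n) = q_jn$ for the first $j$ with $q_jn \in \Z$, and by $\varphi(n) = n$ if there is no such $j$. Let $I$ be the set of positive integers whose forward orbit under $\varphi$ is infinite. Its complement is recursively enumerable. If $I$ were recursive, we could decide whether the process stops: it does not when $n \in I$, and otherwise we run it until it stops or repeats a value. Hence $I$ is not recursively enumerable.

Let $p$ be a common denominator of the $q_j$. For $0 \leq i < p$, there are integers $b_i$ and $n_i > 0$ such that $\varphi(i+pk) = b_i+n_ik$ for all $k \in \Z$. Set $a_i = i$ and $m_i = p$ for these $i$, and set $(a_p,m_p,b_p,n_p) = (0,1,0,1)$. Let $\mathcal{G}$ be the multigraph with vertex set $\Z \times \{1,2\}$ which has, for $0 \leq i \leq p$ and $k \in \Z$, an edge of \emph{colour} $i$ joining
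\[
(a_i+m_ik,\,1) \qquad \text{to} \qquad (b_i+n_ik,\,2).
\]
No two edges at a vertex have the same colour.

\begin{lem} \label{l:cycle}
For $n \geq 1$, the component of $(n,1)$ in $\mathcal{G}$ is a tree if and only if $n \in I$.
\end{lem}

\begin{proof}
Orient the edges of colour $p$ towards $\Z \times \{1\}$, and all other edges towards $\Z \times \{2\}$. Every vertex then has exactly one outgoing edge, and two steps lead from $(n,1)$ to $(\varphi(n),1)$. In such a graph every cycle is directed, and a component contains a cycle if and only if the directed path from any one of its vertices is eventually periodic.
\end{proof}

\subsection{Two fibrations} \label{ss:fibre}

The construction here is an instance of the method of Jankiewicz, Norin and Wise \cite{jnw}, applied to a graph of the kind used by Lodha \cite{lodha}.

Fix an odd integer $d \geq 6p+9$, and let $A_0,A_1,B_0,B_1$ be disjoint copies of $\Z/d$. Join $a \in A_i$ to $a+c \in B_j$ for each $c \in E_{ij}$, where
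\[
E_{00} = \{0,1\}, \qquad E_{10} = \{0,2\}, \qquad E_{01} = \{3,5\}, \qquad E_{11} = \{0,1\}.
\]
As $d$ is odd, each of the four sets $A_i \cup B_j$ spans a cycle. Delete one edge from each of these cycles, and call the resulting bipartite graph $\Omega$. Write $A = A_0 \cup A_1$ and $B = B_0 \cup B_1$.

Two distinct vertices of $A$ have at most one common neighbour. Indeed, for two vertices of the same $A_i$, a common neighbour in one $B_j$ requires their difference to be $\pm 1$, and in the other $B_j$ it requires $\pm 2$; in either case the neighbour is determined. For $a \in A_0$ and $a' \in A_1$, a common neighbour in $B_j$ corresponds to an equation $a'-a = c-c'$ with $c \in E_{0j}$ and $c' \in E_{1j}$. The eight differences $c-c'$ are $-2,-1,\ldots,5$, and they are distinct modulo $d$. So $\Omega$ has no $4$-cycles.

For $0 \leq i \leq p$, let $r_i = 6i$ and $r_i' = 6i+3$, viewed as vertices of $A_1$. These vertices are all distinct, and $r_i$ and $r_i'$ have no common neighbour. Choose functions $h_1,h_2\colon \Omega \to \Z$, positive on $A_1 \cup B_1$ and negative on $A_0 \cup B_0$, such that
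\[
h_1(r_i)-h_1(r_i') = m_i \qquad \text{and} \qquad h_2(r_i)-h_2(r_i') = n_i.
\]

Let $M = W(\Omega)$. Let $\epsilon_A\colon M \to \{\pm 1\}$ be the homomorphism that is $-1$ on $A$ and $1$ on $B$, and let $\epsilon_B$ be the one that is $1$ on $A$ and $-1$ on $B$. Their common kernel $M_0$ is torsion-free, by Lemma \ref{l:finite}. For $j \in \{1,2\}$, define $\chi_j\colon M \to \Z$ by $\chi_j(1) = 0$ and
\[
\chi_j(ga) = \chi_j(g)+\epsilon_A(g)h_j(a), \qquad \chi_j(gb) = \chi_j(g)+\epsilon_B(g)h_j(b) \qquad (a \in A,\ b \in B).
\]
These rules respect the relations of $M$, because every edge of $\Omega$ joins $A$ to $B$. We have $\chi_j(gg') = \chi_j(g)+\chi_j(g')$ whenever $g \in M_0$. In particular, $\chi_j$ is a homomorphism on $M_0$; let $K_j \leq M_0$ be its kernel. Note that $r_ir_i' \in M_0$, with
\begin{equation} \label{e:slopes}
\chi_1(r_ir_i') = m_i \qquad \text{and} \qquad \chi_2(r_ir_i') = n_i.
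\end{equation}
So the element $t = r_pr_p'$ satisfies $\chi_1(t) = \chi_2(t) = 1$.

\begin{lem} \label{l:fibre}
The groups $K_1$ and $K_2$ are free of finite rank.
\end{lem}

\begin{proof}
The Davis complex $\Xi$ of $M$ is a contractible square complex with vertex set $M$, and all its vertex links are copies of $\Omega$. The function $\chi_j$ extends to a map $\Xi \to \mathbb{R}$ that is affine on each square and non-constant on each edge. Every ascending or descending link is one of the four paths spanned by a set $A_i \cup B_{i'}$, so it is contractible. By the Morse lemma of Bestvina and Brady \cite[Lemma 2.5 and Corollary 2.6]{bb}, the inclusion of the zero level set in $\Xi$ is a homotopy equivalence. This level set is therefore a tree, and $K_j$ acts on it freely and cocompactly.
\end{proof}

\subsection{Connecting the counters} \label{ss:counters}

Let $Y$ be obtained from $\Omega$ by adding vertices $s_0,\ldots,s_p$ and $z$, with $s_i$ joined to $r_i$, $r_i'$ and $z$. Then $Y$ is bipartite, with parts $A \cup \{z\}$ and $B \cup \{s_0,\ldots,s_p\}$. Two vertices of the second part have at most one common neighbour, so $Y$ is square-free. Let $S = \langle s_0,\ldots,s_p \rangle$, a free product of groups of order two, and let $D_i = \langle r_i,r_i' \rangle$, an infinite dihedral group.

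\begin{prop} \label{p:meet}
There is a free subgroup $L \leq W(Y \setminus \{z\})$ of finite rank such that, for $n \geq 1$, we have $t^{-n}Lt^n \cap S = 1$ if and only if $n \in I$.
\end{prop}

\begin{proof}
Let $\cZ = (K_1 \backslash M) \sqcup (K_2 \backslash M)$, with the vertices of $\Omega$ acting by right multiplication. The letter $z$ is defined nowhere, and $s_i$ interchanges
\[
K_1t^{a_i}g \quad \text{and} \quad K_2t^{b_i}g \qquad \text{for all } g \in D_i.
\]
This is well defined: $t$ normalises $K_j$, and $K_j \cap D_i = 1$ by \eqref{e:slopes}, so $D_i$ acts freely on both orbits. The domain of $s_i$ is $D_i$-invariant and $s_i$ commutes with $D_i$ there. Hence $\cZ$ is a $Y$-set. No letter fixes a point, since $K_1$ and $K_2$ are torsion-free.

The complex $|\cZ|$ consists of $K_1 \backslash \Xi$ and $K_2 \backslash \Xi$, joined by $p+1$ strips $\mathbb{R} \times [0,1]$, one for each $s_i$. Let $\zeta_n = K_1t^n$ and $L = \Stab(\zeta_0)$. By Lemma \ref{l:yset}(ii) and van Kampen's theorem, $L \cong K_1 * K_2 * F_p$, which is free of finite rank by Lemma \ref{l:fibre}. Moreover, $\Stab(\zeta_n) = t^{-n}Lt^n$.

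Use $\chi_1$ and $\chi_2$ to identify the subset $(K_1 \backslash M_0) \sqcup (K_2 \backslash M_0)$ of $\cZ$ with $\Z \times \{1,2\}$. Since $D_i \cap M_0 = \langle r_ir_i' \rangle$, it follows from \eqref{e:slopes} that the edges of $|\cZ|$ labelled $s_i$ which meet this subset are exactly the edges of $\mathcal{G}$ of colour $i$. The reduced words for elements of $S$ are the words in the $s_i$ with no two consecutive letters equal. So, by Lemma \ref{l:yset}(i), $\Stab(\zeta_n) \cap S \neq 1$ if and only if $\mathcal{G}$ has a non-trivial closed path at $(n,1)$ without backtracking. Now apply Lemma \ref{l:cycle}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:free}]
The commutator subgroup $W_0$ of $W(Y)$ has finite index. Fix a basis $l_1,\ldots,l_r$ of $L \cap W_0$, and let $L_n = t^{-n}(L \cap W_0)t^n$. As $L$ is torsion-free, Proposition \ref{p:meet} shows that $L_n \cap S = 1$ if and only if $n \in I$. Let $T_n$ be the $2r$-tuple consisting of the elements $t^{-n}l_it^n$ and their conjugates by $z$. We have
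\[
W(Y) = W(Y \setminus \{z\}) *_S (S \times \langle z \rangle).
\]
If $L_n \cap S = 1$, then the natural map $L_n * zL_nz \to W(Y)$ is injective by the normal form theorem, so $T_n$ is free. If $1 \neq g \in L_n \cap S$, then $g = zgz$ is a non-trivial relation on $T_n$. Thus $T_n$ is free if and only if $n \in I$.
\end{proof}

\section{Application to right-angled Coxeter groups} \label{s:racg}

Theorem \ref{t:free} concerns elements of infinite order, whereas Theorem \ref{t:realise} concerns involutions. We bridge the gap in Section \ref{ss:tokens} and deduce Theorem \ref{t:main} in Section \ref{ss:main}.

\subsection{Words as products of cliques} \label{ss:tokens}

\begin{prop} \label{p:tokens}
Let $Y$ be a graph of girth at least $5$, and let $f_1,\ldots,f_k \in W(Y)$ be non-trivial. One can effectively construct a square-free graph $Y^+$ of dimension at most $3$ and a clique homomorphism $\psi\colon W(D) \to W(Y^+)$ which is injective if and only if $(f_1,\ldots,f_k)$ is free.
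\end{prop}

We describe the construction first. Let $Y_\kappa$ be $Y$ together with a new isolated vertex $\kappa$. The following is carried out once for each entry $f$ of the tuple, with new vertices and generators each time; we suppress the index of the entry.

Take a reduced word $f = y_1 \cdots y_l$, and put $y_0 = y_{l+1} = \kappa$ and $m = 3l+4$. For $1 \leq j \leq m$, let $\eta_j = y_i$ if $j = 3i+1$, and $\eta_j = 1$ otherwise. Thus $\eta_1 \cdots \eta_m = \kappa f \kappa$. Add to $Y_\kappa$ a path of new vertices $x_1,\ldots,x_{m-1}$, called \emph{tokens}. Whenever $\eta_j \neq 1$, join $\eta_j$ to those of $x_{j-1}$ and $x_j$ that exist. Add generators $v_1,\ldots,v_m$ to $D$, and set
\[
\psi(v_j) = x_{j-1}\eta_jx_j, \qquad \text{where } x_0 = x_m = 1.
\]
This defines $Y^+$ and the clique homomorphism $\psi$.

\begin{proof}[Proof of Proposition \ref{p:tokens}]
Each token has at most one neighbour in $Y_\kappa$, and the \emph{middle} tokens $x_{3i+2}$ have none. So the only triangles of $Y^+$ are the sets $\{x_{3i},y_i,x_{3i+1}\}$, and the dimension is at most $3$. Since $y_i \neq y_{i+1}$, the two neighbours of a middle token have no other common neighbour. Hence no $4$-cycle contains a middle token. Any other token has at most two neighbours that are not middle tokens, and if it has two then they are adjacent. So $Y^+$ is square-free.

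For each entry, let $u = v_1 \cdots v_m$. These $k$ elements have infinite order and lie in different free factors of $W(D)$, so they form a basis of a free subgroup $F$. We have $\psi(u) = \kappa f \kappa$. Thus $\psi|_F$ is injective if and only if the tuple is free. It remains to show that $\psi$ is injective when $\psi|_F$ is. To do so, we build a $Y^+$-set on which $W(D)$ acts freely.

Let $\cZ$ be the quotient of $W(D) \times W(Y_\kappa)$ by the relation $(wu',g) \sim (w,\psi(u')g)$ for $u' \in F$, and write $[w,g]$ for the class of $(w,g)$. The vertices of $Y_\kappa$ act on the right. The group $W(D)$ acts on the left, and it acts freely because $\psi|_F$ is injective. Its orbits $O(g) = \{ [w,g] \mid w \in W(D) \}$ correspond to the cosets $\psi(F)g$.

Put $p_j = v_1 \cdots v_j$ and $g_j = \eta_1 \cdots \eta_j$. For $0 < j < m$ and all $w \in W(D)$, let $x_j$ interchange
\[
[w,g_j] \quad \text{and} \quad [wp_j,1].
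\]
If $x_j$ is adjacent to a vertex $y$ of $Y$, let it also interchange
\[
[w,g_jy] \quad \text{and} \quad [wp_j,y].
\]
This defines an involution, because the two or four orbits involved are distinct. Indeed, $\kappa$ occurs an odd number of times in $g_j$ and an even number of times in each element of $\psi(F)$, which distinguishes $O(g_j)$ and $O(g_jy)$ from $O(1)$ and $O(y)$. Also $O(g) \neq O(gy)$ for every $g$, since $\psi(F)$ is torsion-free. For $1 \leq j \leq m$ we then have
\begin{equation} \label{e:read}
[w,1] \cdot x_{j-1}\eta_jx_j = [wp_{j-1}^{-1},g_j] \cdot x_j = [wv_j,1].
\end{equation}
For $j = m$, the last equality holds because $g_m = \psi(p_m)$ and $p_m = u \in F$.

We check the axiom of a $Y^+$-set for each kind of edge. For edges of $Y_\kappa$ it is clear. For an edge from a token to $Y$, it holds by definition. The tokens $x_1$ and $x_{m-1}$ interchange $[w,\kappa]$ with $[wv_1,1]$ and with $[wv_m,1]$, respectively. Since $v_1$ and $v_m$ are involutions, both tokens commute with $\kappa$.

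Finally, consider $x_{j-1}$ and $x_j$, where $1 < j < m$, and let $P$ be the intersection of their domains. If $\eta_j = 1$, then one of the two is a middle token, and $P = O(1) \cup O(g_j)$. Otherwise $P = O(1) \cup O(\eta_j) \cup O(g_{j-1}) \cup O(g_j)$. In both cases $x_{j-1}$, $x_j$ and $\eta_j$ permute $P$, the last commutes with the other two, and every point of $P$ is reached from $O(1)$ by these permutations. By \eqref{e:read}, the permutation
\[
(x_{j-1}x_j)^2 = (x_{j-1}\eta_jx_j)^2
\]
fixes $O(1)$ pointwise. Conjugation by each of the three permutations preserves or inverts $(x_{j-1}x_j)^2$, so they preserve its fixed set. That set is therefore all of $P$, and $x_{j-1}$ and $x_j$ commute on $P$. Thus $\cZ$ is a $Y^+$-set.

By \eqref{e:read}, for each $w \in W(D)$ some word representing $\psi(w)$ can be read from $[1,1]$ and ends at $[w,1]$. If $\psi(w) = 1$, then $[w,1] = [1,1]$ by Lemma \ref{l:yset}(i), and so $w = 1$.
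\end{proof}

\subsection{Proof of Theorem \ref{t:main}} \label{ss:main}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $Y$ and $T_n$ be as in Theorem \ref{t:free}, so that $Y$ has girth at least $6$. Apply Proposition \ref{p:tokens} to $T_n$, and Theorem \ref{t:realise} to the resulting clique homomorphism. This computes from $n$ a pair of square-free graphs $\Delta_n$ and $\Gamma_n$, of dimension at most $11$, such that $W(\Delta_n)$ embeds in $W(\Gamma_n)$ if and only if $T_n$ is free.If the set of pairs admitting an embedding were recursively enumerable, then $\{ n \mid T_n \text{ is free} \}$ would be too, contrary to Theorem \ref{t:free}. The groups $W(\Delta_n)$ and $W(\Gamma_n)$ are hyperbolic and come with explicit presentations, which gives the last assertion.
\end{proof}

\begin{rmk}
We have not tried to optimise the bound $11$. By \cite{gen19} it cannot be lowered to $2$, and we leave the intermediate dimensions open. Both graphs in Theorem \ref{t:main} vary with $n$, and our argument does not show that the target can be fixed.
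\end{rmk}

\section{Torsion-free groups} \label{s:tf}

For Theorem \ref{t:tf} we replace the frame by copies of a group with property (T), and hyperplanes by edges of a Bass--Serre tree. We use the following known results.
\begin{enumerate}
\item Torsion-free hyperbolic groups are Hopfian \cite{sela99}, and the one-ended ones are co-Hopfian \cite{sela97}.
\item A non-elementary torsion-free hyperbolic group contains a malnormal quasiconvex free subgroup of rank $2$ \cite{kap99}. It therefore contains one of rank $3$, because $F_2$ does.
\item A tree product of hyperbolic groups with quasiconvex edge groups is hyperbolic if there is a bound on the lengths of paths in its Bass--Serre tree fixed by non-trivial elements \cite{bf,kap01}.
\end{enumerate}

Let $R$ be a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. It is hyperbolic of cohomological dimension $8$ and has property (T), so it is one-ended and fixes a vertex whenever it acts on a tree without inversions \cite{bhv}. Choose a malnormal quasiconvex subgroup $\langle e \rangle * Q \leq R$, where $e \neq 1$ and $Q \cong F_2$.

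Let $Y$, $k$ and $T_n$ be as in Theorem \ref{t:free}. Take copies $R_1,\ldots,R_k$ of $R$, write $e_i \in R_i$ for the copy of $e$, and set
\[
H = R_1 *_Q R_2 *_Q \cdots *_Q R_k.
\]
As $Q$ is malnormal and quasiconvex in $R$, the group $H$ is torsion-free and hyperbolic. We may also regard $H$ as a tree product with centre $F(e_1,\ldots,e_k) * Q$, leaves $R_i$ and edge groups $\langle e_i \rangle * Q$.

The commutator subgroup $W_0$ of $W(Y)$ is torsion-free and hyperbolic, and it has cohomological dimension at most $2$. Let $f_1,\ldots,f_k \in W_0$ be pairwise non-commuting. Cyclic subgroups of $W_0$ that meet non-trivially commute, so $\langle f_i \rangle \cap \langle f_j \rangle = 1$ for $i \neq j$. Put
\[
V = W_0 * Q \qquad \text{and} \qquad U_i = \langle f_i \rangle * Q \leq V.
\]
Let $G$ be the tree product with centre $V$ and leaves $R_i$, in which $U_i$ is identified with $\langle e_i \rangle * Q$ by sending $f_i$ to $e_i$ and fixing $Q$. By malnormality, a non-trivial element of $G$ fixes at most one edge at each vertex of the Bass--Serre tree that lies over a leaf. So it fixes no path of length $3$, and $G$ is torsion-free and hyperbolic.

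\begin{lem} \label{l:cosets}
Suppose a non-cyclic subgroup $P \leq V$ fixes two distinct points of $\bigsqcup_i V/U_i$. Then, after conjugating $P$ in $V$, its fixed points are among the $k$ trivial cosets.
\end{lem}

\begin{proof}
Identify the edges of the Bass--Serre tree of $V = W_0 * Q$ with the elements of $V$. Each coset $gU_i$ is the edge set of a subtree. At a vertex of type $W_0$ on this subtree, its edges form a coset of $\langle f_i \rangle$. Since $\langle f_i \rangle \cap \langle f_j \rangle = 1$ for $i \neq j$, the subtrees of two distinct cosets share at most one edge at each vertex of type $W_0$. Their intersection is therefore bounded or empty.

By hypothesis $P$ preserves two of these subtrees. Edge stabilisers are trivial, so the two subtrees meet, and $P$ fixes a vertex of their intersection. The stabiliser in $gU_ig^{-1}$ of a vertex of type $W_0$ on the subtree $gU_i$ is cyclic. So the fixed vertex has type $Q$, and we may assume that it is the coset $Q$. It is the only vertex fixed by $P$, and hence lies on every $P$-invariant subtree. The only subtrees $gU_i$ containing it are $U_1,\ldots,U_k$.
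\end{proof}

\begin{prop} \label{p:tf}
The group $H$ embeds in $G$ if and only if $(f_1,\ldots,f_k)$ is free.
\end{prop}

\begin{proof}
Let $\nu\colon H \to G$ be the homomorphism that is the identity on each $R_i$. It sends $e_i$ to $f_i$. By the second description of $H$ and Lemma \ref{l:tree}, $\nu$ is injective if and only if the tuple is free. So it suffices to show that $\nu$ is injective whenever there is an embedding $\Phi\colon H \to G$.

Each $\Phi(R_i)$ fixes a vertex $\xi_i$ of the Bass--Serre tree of $G$. Since $V$ has cohomological dimension at most $2$, the vertex $\xi_i$ lies over a leaf. Since $R$ is co-Hopfian, $\Phi(R_i)$ is the whole stabiliser of $\xi_i$. In particular, the $\xi_i$ are distinct.

The group $\Phi(Q)$ fixes all the $\xi_i$, and it fixes at most one edge at each vertex lying over a leaf. Its fixed subtree is therefore a star, and after conjugating we may assume that the centre is the vertex $V$. The edges at this vertex form the set $\bigsqcup_i V/U_i$, and $\Phi(Q)$ fixes the $k$ edges leading to the $\xi_i$. By Lemma \ref{l:cosets}, after a further conjugation these are the $k$ trivial cosets. Hence
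\[
\Phi(H) = \langle R_1,\ldots,R_k \rangle = \nu(H).
\]
So $\Phi^{-1} \circ \nu$ is a surjective endomorphism of $H$. As $H$ is Hopfian, $\nu$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tf}]
Suppose some algorithm decides whether $H$ embeds in a given torsion-free hyperbolic group. Given $n$, use the solution of the word problem in $W(Y)$ to test whether two entries of $T_n$ commute. If so, $T_n$ is not free. If not, we can write down a finite presentation of the group $G$ associated to $T_n$, and decide by Proposition \ref{p:tf} whether $T_n$ is free. This contradicts Theorem \ref{t:free}.
\end{proof}

\end{document}
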